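\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openproblem}{Open Problem}

\title{The Johnson--Lindenstrauss Bound Fails Online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study dimension reduction for Euclidean points that arrive one at a time and are chosen by an adaptive adversary. Offline, and online against an oblivious adversary, $O(\eps^{-2}\log n)$ dimensions suffice for distortion $1+\eps$. We show that no bound polynomial in $\log n$ and $1/\eps$ holds against an adaptive adversary.
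\begin{itemize}
\item Every online embedding of $n$ points with distortion $1+\eps$ needs dimension at least $\min\{\exp(c\eps^{-1/4}),n^c\}\cdot\ln n$. For $\eps\le c/\ln^4 n$, it needs dimension $n^{1/2-o(1)}$.
\item If $n\ge e^{1/\eps}$, the bound $\exp(c\eps^{-1/4})\ln n$ holds even when the points arrive in just two batches and the second batch may use any number of additional coordinates. In contrast, $O(\eps^{-2}\log n)$ dimensions are known to suffice when the second batch is a single point.
\end{itemize}
Both results apply to arbitrary nonlinear maps, and to additive approximation of inner products. For inner products and two batches, we show that the dependence on $\eps$ is indeed exponential in a power of $1/\eps$.
\end{abstract}

\section{Introduction}
In this paper, we determine whether the Johnson--Lindenstrauss bound survives when the points are chosen adaptively. Recall that the \emph{distortion} of an injective map $f$ is the ratio between the largest and the smallest value of $|f(x)-f(x')|/|x-x'|$. The Johnson--Lindenstrauss lemma~\cite{JL84} states that any $n$ points in Euclidean space embed into $\R^m$ with distortion $1+\eps$, where $m=O(\eps^{-2}\log n)$. The optimal dimension in the offline problem is now known up to a constant factor for all values of the parameters~\cite{LN17,AK17,Jain26}.

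\paragraph{Online dimension reduction.}
Online embeddings were introduced by Indyk, Magen, Sidiropoulos, and Zouzias~\cite{IMSZ10}. Newman and Rabinovich~\cite{NR20} studied them against an adaptive adversary, and raised the problem of understanding the trade-off between distortion and dimension in that model. We consider this problem for Euclidean inputs and distortion close to $1$.

\begin{definition}[Online embedding]
An online algorithm with target dimension $m$ receives points $x_1,\dots,x_n$ of a Euclidean space. It must output $f(x_t)\in\R^m$ before it sees $x_{t+1}$, and it cannot change earlier outputs. It has distortion $1+\eps$ if, for every input sequence, the resulting map $f$ has distortion at most $1+\eps$.
\end{definition}

The algorithm may know $n$, $\eps$, and the coordinates of the points, and its running time is unrestricted. We state our results for deterministic algorithms. They extend to randomized ones: the interaction is a game of finite length with perfect information, so if the algorithm has no winning strategy, then the adversary has one, and it succeeds for every outcome of the algorithm's coins.

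\begin{quote}
Is there an online algorithm with distortion $1+\eps$ and target dimension $O(\eps^{-2}\log n)$, or at least $\mathrm{poly}(\log n,1/\eps)$?
\end{quote}

A random projection works if the sequence is fixed in advance. An adaptive adversary defeats it, and every other linear map, by presenting a basis and then a vector in the kernel. This attack does not defeat nonlinear maps. Terminal embeddings~\cite{EFN17,MMMR18,NN19} map $n$ points into $O(\eps^{-2}\log n)$ dimensions so that \emph{any} further point can be placed with all of its $n$ distances correct up to a factor of $1+\eps$. One could hope to continue in this way indefinitely. We prove that this is impossible, and so the answer to the question is negative.

\subsection{Results}
We call a map $f$ on a set of unit vectors \emph{$\eps$-accurate} if
\[
|\ip{f(x)}{f(x')}-\ip{x}{x'}|\le\eps\qquad\text{for all }x,x'\text{, including }x=x'.
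\]
Below, $c$, $\eps_0$, and $n_0$ are positive absolute constants.

\paragraph{Online embeddings.}
Our main result is the following lower bound.

\begin{theorem}\label{thm:online}
Let $0<\eps\le\eps_0$ and $n\ge n_0$. Every online algorithm for $n$ points with distortion $1+\eps$ has target dimension
\[
m\ge\min\{\exp(c\eps^{-1/4}),\,n^c\}\cdot\ln n .
\]
If $\eps\le c/\ln^4n$, then $m\ge c\sqrt n/\ln^9n$. The same bounds hold for online algorithms that receive unit vectors and always produce an $\eps$-accurate map.
\end{theorem}

To our knowledge, the best previous lower bound was the offline one, which is at most $O(\eps^{-2}\log n)$. For $\eps=c/\ln^4n$, the offline dimension is $O(\log^9n)$, while the online dimension is $n^{\Omega(1)}$. Polylogarithmic dimension is impossible online as soon as $\eps=o((\log\log n)^{-4})$.

\paragraph{Two batches.}
Following~\cite{MMMR18}, we call $f':X'\to\R^{m'}$ an \emph{outer extension} of $f:X\to\R^m$ if $X\subset X'$, $\R^m\subset\R^{m'}$, and $f'=f$ on $X$. Outer extensions that increase the distortion by a constant factor always exist, and so do one-point outer extensions that keep it close to $1$~\cite{MMMR18}. We show that no embedding of dimension $\mathrm{poly}(1/\eps)\log n$ can be extended near-isometrically to every batch of $n$ points.

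\begin{theorem}\label{thm:batch}
Let $0<\eps\le\eps_0$ and $n\ge e^{1/\eps}$. There is a Euclidean set $X$ with the following property. For every $m\le\exp(c\eps^{-1/4})\ln n$ and every $f:X\to\R^m$, there is a set $X'\supset X$ of at most $n$ points such that every outer extension of $f$ to $X'$ has distortion greater than $1+\eps$. Similarly, there are such sets of unit vectors for which no outer extension is $\eps$-accurate.
\end{theorem}

The second statement has the right form, up to the power of $\eps$ in the exponent.

\begin{theorem}\label{thm:upper}
For every $0<\eps<1$ and every set $X$ of $n\ge2$ unit vectors in $\R^d$, there is a map $f:X\to\R^m$ with $m\le\exp(O(1/\eps))\ln n$ that has an $\eps$-accurate outer extension to the whole unit sphere.
\end{theorem}

For fixed $\eps$, our lower bounds are linear in $\log n$. We do not resolve the following questions.

\begin{openproblem}
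Is there an online algorithm with distortion $1+\eps$ and target dimension $C(\eps)\log n$? What is the right power of $\eps$ in the exponent in Theorem~\ref{thm:batch}?
\end{openproblem}

\paragraph{Prior work on adaptive adversaries.}
For general metrics, the optimal online distortion into Hilbert space lies between $\Omega(\sqrt n)$~\cite{NR20} and $O(\sqrt n\log n)$~\cite{BFT24}. Euclidean inputs, on the other hand, embed isometrically online into $\R^{n-1}$. Licht, Newman, and Rabinovich~\cite{LNR26} showed that for ultrametrics and related tree metrics, online embeddings into low-dimensional Euclidean spaces are nearly as good as offline ones. Adaptive attacks on \emph{linear} sketches were given by Hardt and Woodruff~\cite{HW13} and, most recently, by Cohen and Stemmer~\cite{CS26}. These attacks target one fixed linear map, whereas our algorithm may choose every image afresh.

\paragraph{Prior work on unitary synthesis.}
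Our adversary uses an idea from the recent solution~\cite{OAI26} of the unitary synthesis problem of Aaronson and Kuperberg~\cite{AK07}; see also~\cite{LQ26}. The idea is to shrink a unitary matrix recursively by feeding some of its outputs back to its inputs through random phases, and to keep only the low-order terms in the phases. It belongs to that line of work, and the underlying formula is the classical transfer function of a unitary colligation. We prove the block version that we need (Lemma~\ref{lem:feedback}). What we add is the application to embeddings. It rests on revealing the random signs gradually, and on processing $\Theta(\log n/\log(1/\eps))$ coordinates as one unit.

\paragraph{Roadmap.}
In Section~\ref{sec:tree}, we construct a tree of queries that no embedding can answer accurately. In Section~\ref{sec:apps}, we derive Theorems~\ref{thm:online} and~\ref{thm:batch} from it. In Section~\ref{sec:upper}, we prove Theorem~\ref{thm:upper}.

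\subsection{Preliminaries}
For matrices, $|\cdot|$ and $\ip{\cdot}{\cdot}$ denote the Frobenius norm and inner product. A \emph{contraction} is a matrix of operator norm at most $1$. We identify $\C^d$ with $\R^{2d}$, and a complex matrix with the corresponding real matrix. This preserves products and the positive semidefinite order $\preceq$, and it turns the adjoint $M^*$ into the transpose. Frobenius norms always refer to the real matrix. For a random finite family of matrices $(M_i)$, we write
\[
\|(M_i)\|=\Bigl(\E\sum_i|M_i|^2\Bigr)^{1/2}.
\]

We use two standard facts.
\begin{itemize}
\item[(F1)] Let $g,g'$ be standard Gaussian vectors with $\E g'g^{\mathsf T}=\rho I$, and let $\phi$ be a square integrable vector-valued function. Then $\E\ip{\phi(g)}{\phi(g')}=\sum_{j\ge0}\rho^ja_j$, where $a_j$ is the squared $L_2$ norm of the degree-$j$ Hermite component of $\phi$; see~\cite[Chapter 11]{OD14}.
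\item[(F2)] The mean of an integrable $\R^d$-valued function is a convex combination of at most $d+1$ values that the function takes on any prescribed set of full measure (Carath\'eodory's theorem).
\end{itemize}

\begin{claim}\label{cl:norm}
Let $f$ have distortion at most $1+\eps\le2$ on a set consisting of $0$ and unit vectors $x_1,x_2,\dots$. Then $F(x)=(f(x)-f(0))/|f(x_1)-f(0)|$ is $9\eps$-accurate on the unit vectors.
\end{claim}
\begin{proof}
The map $F$ preserves squared distances up to a factor of $1\pm3\eps$, and $F(0)=0$. By polarization, the error in $\ip{x}{x'}$ is at most $\frac32\eps(|x|^2+|x'|^2+|x-x'|^2)\le9\eps$.
\end{proof}

\section{A hard query tree}\label{sec:tree}
A \emph{query tree} is a finite rooted tree with a finite set of unit vectors at each node. A \emph{response} assigns, at each node, an image in a Hilbert space to each vector of that node. The response is \emph{$\eps$-accurate} if, along every root-to-leaf path, the images define an $\eps$-accurate map. In particular, a vector that appears twice on a path gets the same image both times. In this section, we prove the following theorem.

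\begin{theorem}\label{thm:tree}
Let $T>800$ and $k\ge1$ be integers, and put
\[
K=2kT,\qquad \eps_T=10^{-11}(\ln T)^{-4}.
\]
There is a finite set $X$ of unit vectors in $\R^K$ such that, for every $m\le K/4$ and every $f:X\to\R^m$, there is a query tree with $X$ at its root and with these properties:
\begin{enumerate}
\item every root-to-leaf path contains $O(T^2\ln^2T)\cdot\eps_T^{-4k}$ vectors;
\item the tree has $K^{O(\ln^2T)}$ leaves;
\item no $\eps_T$-accurate response, in any Hilbert space containing $\R^m$, agrees with $f$ at the root.
\end{enumerate}
\end{theorem}

Throughout the section, we write $\eps=\eps_T$ and $\delta=16\sqrt\eps$.

\medskip
\noindent\textit{Informal overview of the proof.}
The images of the basis vectors define a linear map $Y:\R^K\to\R^m$ with a large kernel. An accurate map preserves a relation $x=x_1+x_2$ up to a relative error of $O(\sqrt\eps)$. It is tempting to build a kernel vector through a binary tree of partial sums, and to argue that its image must be small. This fails, because the algorithm can add the same tiny correction to many partial sums, and these corrections add up.

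The algorithm cannot do this if the partial sums are later combined with random signs. Then its errors add in squares, and each level of the tree costs only $O(\sqrt\eps)$. A vector that is required to lie in the kernel, however, does not have random signs.

Instead, we take the reflection $U$ that fixes most of the space and satisfies $YU=-Y$. We generate a random vector $u$ and the vector $Uu$ \emph{simultaneously}, both as iterated sums with fresh random signs. The feedback construction does this in $O(\ln^2T)$ levels, measured with their weights. If $\sqrt\eps\ln^2T$ is small, the two images are close to $Yu$ and $-Yu$. They nearly cancel, although $u+Uu$ is long.

Finally, we work with $2k$-tuples of vectors rather than single vectors. Multiplying a tuple by any contraction costs just one level, at the price of $\eps^{-4k}$ queries. Hence the number of levels depends only on $T$, and we gain a factor of $k$ in the dimension.

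\subsection{Approximate linearity}
Let $q:\R\to\R$ clip its argument to $[-1/(5\eps),1/(5\eps)]$ and then round it toward zero to a multiple of $\eps/2$. This function is odd and takes at most $\eps^{-2}$ values. For a standard Gaussian $\gamma$, we have $\E q(\gamma)^2\le1$ and
\[
\E(q(\gamma)-\gamma)^2\le\eps^2/4+(5\eps)^4\,\E\gamma^6\le\eps^2 .
\]
We apply $q$ to vectors coordinatewise.

A \emph{wire} is a real $K\times2k$ matrix $w$. To \emph{expose} $w$ is to query the vectors $wq(g)/|wq(g)|$ for all $g\in\R^{2k}$ with $wq(g)\ne0$. There are at most $\eps^{-4k}$ of them.

Let $F$ be an $\eps$-accurate map on the queried vectors. Extend it by $F(sx)=sF(x)$ for $s\ge0$, so that
\begin{equation}\label{eq:hom}
|\ip{F(x)}{F(x')}-\ip{x}{x'}|\le\eps|x||x'| .
\end{equation}
For an exposed wire $w$ and a standard Gaussian $g\in\R^{2k}$, define
\[
\phi_w(g)=F(wq(g)),\qquad \Phi(w)=\E\,\phi_w(g)g^{\mathsf T}.
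\]
Note that $\Phi(w)$ is determined by the time $w$ has been exposed. The zero wire is always exposed, and $\Phi(0)=0$.

\begin{lemma}\label{lem:lift}
For exposed wires $w,w'$ and every $2k\times2k$ contraction $P$,
\[
|\ip{\Phi(w)}{\Phi(w')P}-\ip{w}{w'P}|\le30\eps|w||w'| .
\]
\end{lemma}
\begin{proof}
Let $g,g'$ be jointly Gaussian, each standard, with $\E g'g^{\mathsf T}=P$. Then $\E\ip{wg}{w'g'}=\ip{w}{w'P}$. The coordinates of $q(g)$ are independent and centered, and so are those of $q(g)-g$. Thus $\E|wq(g)|^2\le|w|^2$ and $\E|w(q(g)-g)|^2\le\eps^2|w|^2$, and likewise for $w'$. By \eqref{eq:hom} and Cauchy--Schwarz,
\begin{equation}\label{eq:corr}
|\E\ip{\phi_w(g)}{\phi_{w'}(g')}-\ip{w}{w'P}|\le3\eps|w||w'| .
\end{equation}
Apply \eqref{eq:corr} with $w'=w$ and $P=0,\ I,\ I/2$. In the notation of (F1),
\[
a_0\le3\eps|w|^2,\qquad \sum_ja_j\le(1+3\eps)|w|^2,\qquad \sum_j2^{-j}a_j\ge(\tfrac12-3\eps)|w|^2 .
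\]
Therefore,
\[
\tfrac14\sum_{j\ge2}a_j\le\tfrac12\sum_ja_j-\sum_j2^{-j}a_j+\tfrac12a_0\le6\eps|w|^2 .
\]
The degree-one component of $\phi_w$ is $\Phi(w)g$. So $\phi_w(g)=\Phi(w)g+r_w(g)$, where $r_w$ is orthogonal to all linear functions and $\E|r_w(g)|^2\le27\eps|w|^2$.

Since $\E[g'\mid g]$ and $\E[g\mid g']$ are linear, the mixed terms vanish in the expansion
\[
\E\ip{\phi_w(g)}{\phi_{w'}(g')}=\ip{\Phi(w)}{\Phi(w')P}+\E\ip{r_w(g)}{r_{w'}(g')}.
\]
The last term is at most $27\eps|w||w'|$ in absolute value. Together with \eqref{eq:corr}, this proves the lemma.
\end{proof}

Split the $K\times K$ identity matrix into $T$ wires $E_1,\dots,E_T$. Let $X$ be the set of vectors queried in exposing them. The map $f:X\to\R^m$ determines the $m\times K$ matrix
\[
Y=(\Phi(E_1),\dots,\Phi(E_T)).
\]
Define the \emph{error} of an exposed wire by $e(w)=\Phi(w)-Yw$. Then $e(E_a)=0$ for every $a$. We view a row $\bw=(w_1,\dots,w_t)$ of wires as a single matrix, and apply $\Phi$ and $e$ to it blockwise.

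\begin{corollary}\label{cor:lin}
Let $w_0,w_1,w_2$ be exposed wires with $w_0=w_1P_1+w_2P_2$, where $P_1,P_2$ are contractions. Then
\[
|e(w_0)-e(w_1)P_1-e(w_2)P_2|\le\delta\,(|w_1|^2+|w_2|^2)^{1/2}.
\]
\end{corollary}
\begin{proof}
Put $P_0=-I$, so that $\sum_iw_iP_i=0$. The left side equals $|\sum_i\Phi(w_i)P_i|$. Expand its square and apply Lemma~\ref{lem:lift} with the contractions $P_jP_i^{\mathsf T}$. The square is at most $30\eps(|w_0|+|w_1|+|w_2|)^2\le240\eps(|w_1|^2+|w_2|^2)$.
\end{proof}

\subsection{Feedback}
In this subsection, matrices are complex and consist of $k\times k$ blocks. Let $S$ be a unitary matrix with $t\times t$ blocks, where $t\le T$. Let $1\le b<t$ and $\mu=b/t$. Choose $\alpha,\beta\in\mathbb Z_t$ independently and uniformly, and consider the ordered sets
\[
\Gamma=(\alpha+1,\dots,\alpha+b),\qquad \Gamma'=(\beta+1,\dots,\beta+b).
\]
Write
\[
S=\begin{pmatrix}A&B\\C&D\end{pmatrix},
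\]
where the second group of block columns is $\Gamma$ and the second group of block rows is $\Gamma'$.

Let $Z=\diag(Z_1,\dots,Z_b)$, where the $Z_i$ are unitary $k\times k$ matrices. If $I-DZ$ is invertible, define $S^+=A+BZ(I-DZ)^{-1}C$ and
\begin{align*}
W&=\begin{pmatrix}I\\Z(I-DZ)^{-1}C\end{pmatrix},&\wt W&=\begin{pmatrix}I\\ZC\end{pmatrix},\\
V&=\begin{pmatrix}I\\Z^*(I-D^*Z^*)^{-1}B^*\end{pmatrix},&\wt V&=\begin{pmatrix}I\\Z^*B^*\end{pmatrix}.
\end{align*}
The lower block rows are placed at the positions $\Gamma$ in $W$ and $\wt W$, and at the positions $\Gamma'$ in $V$ and $\wt V$. The matrix $I-D^*Z^*$ is invertible because $\det(I-ZD)=\det(I-DZ)$.

\begin{lemma}\label{lem:feedback}
Whenever $I-DZ$ is invertible, $S^+$ is unitary and $SW=VS^+$. If the $Z_i$ are independent and Haar distributed, then $I-DZ$ is almost surely invertible, and
\begin{equation}\label{eq:mom}
\E WW^*\preceq I,\qquad \E W\wt W^*=\E\wt W\wt W^*=(1-\mu^2)I,
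\end{equation}
where the expectation is over $\alpha,\beta,Z$. The same holds for $V,\wt V$.
\end{lemma}
\begin{proof}
Let $\xi=(\xi_1,\xi_2)=W\xi_1$ and $\eta=(\eta_1,\eta_2)=S\xi$. Then $\eta_1=S^+\xi_1$ and $\eta_2=(I-DZ)^{-1}C\xi_1$, so $\xi_2=Z\eta_2$. Since $|\xi|=|\eta|$ and $|\xi_2|=|\eta_2|$, the square matrix $S^+$ is an isometry. From $\xi=S^*\eta$, we get $\xi_2=B^*\eta_1+D^*Z^*\xi_2$. Solving for $\xi_2$ and using $\eta_2=Z^*\xi_2$ gives $\eta=V\eta_1$. Hence $SW=VS^+$.

The distribution of $Z$ is invariant under multiplication by $e^{\mathrm i\theta}$. Fix $\alpha,\beta,Z$ and put $M=DZ$. The matrix $I-e^{\mathrm i\theta}M$ is invertible for all but finitely many $\theta\in[0,2\pi)$, which gives almost sure invertibility.

Since $CC^*=I-DD^*=I-MM^*$, telescoping gives
\[
\sum_{j\ge0}M^jCC^*(M^*)^j\preceq I .
\]
Thus $M^jC\to0$, and in finite dimension this convergence is geometric. After we replace $Z$ with $e^{\mathrm i\theta}Z$, the lower part of $W$ becomes $\sum_{j\ge0}e^{\mathrm i(j+1)\theta}ZM^jC$. The lower part of $\wt W$ is the term with $j=0$. Averaging over $\theta$, we get
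\[
\E_\theta WW^*\preceq I,\qquad \E_\theta W\wt W^*=\E_\theta\wt W\wt W^*=\diag(I,\,ZCC^*Z^*).
\]

Now average over $Z$. The off-diagonal blocks of $ZCC^*Z^*$ vanish. Its $i$-th diagonal block becomes $(1-k^{-1}\mathrm{tr}\,D_iD_i^*)I$, where $D_i$ is block row $\beta+i$ of $S$ restricted to the columns $\Gamma$, and the trace is the complex trace. These $bk$ columns of $S$ are unit vectors, so the average of $k^{-1}\mathrm{tr}\,D_iD_i^*$ over $\beta$ equals $b/t=\mu$. Finally, each block index belongs to $\Gamma$ with probability $\mu$. This proves \eqref{eq:mom}. The statement for $V,\wt V$ is the same statement for $S^*$ and $Z^*$.
\end{proof}

We need a finitely supported version of this distribution, in which some of the randomness consists of signs. Let $h=\lceil\log_2T\rceil$, and identify the indices $i\in\{1,\dots,b\}$ with distinct strings $i_1\cdots i_h\in\{0,1\}^h$. For independent uniform signs $\sigma_1,\dots,\sigma_{h+1}$, let
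\begin{equation}\label{eq:signs}
Z_i=\chi_iZ_i^0,\qquad \chi_i=\sigma_{h+1}\prod_{j=1}^h\sigma_j^{\,i_j}.
\end{equation}

\begin{corollary}\label{cor:finite}
For each $(\alpha,\beta)$, there is a distribution on at most $3K^2+1$ block diagonal unitary matrices $Z^0$ with the following property. If $Z$ is given by \eqref{eq:signs}, with signs independent of $\alpha,\beta,Z^0$, then $I-DZ$ is always invertible, and \eqref{eq:mom} holds for $W,\wt W$ and for $V,\wt V$.
\end{corollary}
\begin{proof}
If the blocks of $Z^0$ are independent and Haar distributed, then so are those of $Z$. Consider the six matrices whose expectations appear in Lemma~\ref{lem:feedback}, averaged over the signs, as a function of $Z^0$. This function is integrable and has at most $12(kt)^2\le3K^2$ real coordinates. Apply (F2) on the set of those $Z^0$ for which $I-DZ$ is invertible for all choices of signs.
\end{proof}

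\subsection{One step of the adversary}
The adversary maintains a unitary matrix $S$ with $t\times t$ blocks and two rows $\bw,\bw'$ of $t$ exposed wires. One step replaces them with
\[
S^+,\qquad \bw^+=\bw\wt W,\qquad \bw'^+=\bw'\wt V .
\]
The adversary first samples $\alpha,\beta,Z^0$ as in Corollary~\ref{cor:finite}, but does not yet sample the signs. For the row $\bw$, put $G_{ia}=Z_i^0C_{ia}$ for $a\notin\Gamma$. Then
\[
w_a^+=w_a+\sum_{i=1}^b\chi_i\,w_{\alpha+i}G_{ia},\qquad \sum_aG_{ia}G_{ia}^*\preceq I .
\]
The new wires are exposed in three stages.

\medskip\noindent\textbf{Stage 1: splitting.}
For each $i$, take a complete binary tree of depth $h$. Put the matrices $G_{ia}$, padded with zero matrices, at its leaves. Let $M_\nu$ be the matrix at $\nu$ if $\nu$ is a leaf, and $I$ if $\nu$ is the root. For every other node, let $M_\nu=(\sum G_{ia}G_{ia}^*)^{1/2}$, where the sum is over the leaves below $\nu$. Expose all the wires $w_{\alpha+i}M_\nu$. In particular, this exposes
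\[
p^0_{i,a}=w_{\alpha+i}G_{ia}.
\]
Set $p^0_{i,a}=0$ for the unused strings $i\in\{0,1\}^h$.

\medskip\noindent\textbf{Stage 2: summing.}
For $j=1,\dots,h$ in turn, sample $\sigma_j$ and then expose
\[
p^j_{\tau,a}=p^{j-1}_{0\tau,a}+\sigma_j\,p^{j-1}_{1\tau,a}\qquad(\tau\in\{0,1\}^{h-j},\ a\notin\Gamma).
\]
Write $p^h_a$ for the wires of the last level.

\medskip\noindent\textbf{Stage 3: updating.}
Sample $\sigma_{h+1}$ and expose $w_a^+=w_a+\sigma_{h+1}p^h_a$ for $a\notin\Gamma$.

\medskip
The row $\bw'$ is treated in the same way, with $\Gamma'$ in place of $\Gamma$ and with $G_{ia}=(Z_i^0)^*(B^*)_{ia}$. The two rows use the same signs and advance together. That is, each sign is sampled after the preceding level has been exposed for both rows.

The outcomes of the random choices are the branches of the query tree. Fix an $\eps$-accurate response to the tree. The error of a wire then depends only on the choices made before the wire was exposed. In the next lemma, the norm $\|\cdot\|$ averages over all choices, including those of earlier steps.

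\begin{lemma}\label{lem:step}
Let $\lambda=3h\delta\sqrt K$. Suppose that $\|\bw\|\le\sqrt K$ and $\|e(\bw)\|\le R$, where $R\ge\lambda$. Then
\[
\|\bw^+\|\le\sqrt K,\qquad \|e(\bw^+)\|\le R+2\mu\lambda+\delta\sqrt K .
\]
The same holds for $\bw'$.
\end{lemma}
\begin{proof}
\textbf{Stage 1.} Fix $i$ and write $w=w_{\alpha+i}$. If $\nu',\nu''$ are the children of $\nu$, then
\[
M_{\nu'}M_{\nu'}^*+M_{\nu''}M_{\nu''}^*\preceq M_\nu M_\nu^* .
\]
Hence $(M_{\nu'},M_{\nu''})=M_\nu(P',P'')$ for some contraction $(P',P'')$, obtained by multiplying by the pseudoinverse of $M_\nu$. It follows that $\sum_\nu|wM_\nu|^2\le|w|^2$ on every level. By Corollary~\ref{cor:lin},
\[
\bigl|\bigl(e(wM_{\nu'}),e(wM_{\nu''})\bigr)-e(wM_\nu)(P',P'')\bigr|\le\sqrt2\,\delta|wM_\nu| .
\]
So the quantity $(\sum_\nu|e(wM_\nu)|^2)^{1/2}$ grows by at most $\sqrt2\,\delta|w|$ from one level to the next.

The choice of $\alpha$ is independent of $\bw$ and $e(\bw)$, and each index lies in $\Gamma$ with probability $\mu$. Summing over $i$ and taking expectations, we get
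\[
\|p^0\|\le\sqrt{\mu K},\qquad \|e(p^0)\|\le\sqrt\mu\,(R+2h\delta\sqrt K).
\]

\noindent\textbf{Stage 2.} The sign $\sigma_j$ is independent of the wires $p^{j-1}$ and of their errors. Therefore $\|p^j\|=\|p^{j-1}\|$, and the family
\[
\bigl(e(p^{j-1}_{0\tau,a})+\sigma_je(p^{j-1}_{1\tau,a})\bigr)_{\tau,a}
\]
has norm exactly $\|e(p^{j-1})\|$. By Corollary~\ref{cor:lin}, this family is within $\delta\|p^{j-1}\|$ of $e(p^j)$. After $h$ levels,
\[
\|p^h\|\le\sqrt{\mu K},\qquad \|e(p^h)\|\le\sqrt\mu\,(R+\lambda).
\]

\noindent\textbf{Stage 3.} The same argument with $\sigma_{h+1}$ gives $\|\bw^+\|^2=(1-\mu)\|\bw\|^2+\|p^h\|^2\le K$ and
\[
\|e(\bw^+)\|\le\bigl((1-\mu)R^2+\mu(R+\lambda)^2\bigr)^{1/2}+\delta\sqrt K .
\]
Since $\lambda\le R$, the expression under the square root is at most $R^2+3\mu R\lambda\le(R+2\mu\lambda)^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tree}}
\begin{proof}
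Consider the smallest complex subspace of $\C^{kT}=\R^K$ that contains the rows of $Y$. Its real dimension is at most $2m\le K/2$. Let $\Pi$ be the orthogonal projection onto its orthogonal complement, and let $U=2\Pi-I$. Then $U$ is a complex unitary matrix, and
\begin{equation}\label{eq:Pi}
Y\Pi=0,\qquad |\Pi|^2\ge K/2 .
\end{equation}

\noindent\textbf{The tree.}
Start with $t=T$, $S_0=U$, and $\bw=\bw'=(E_1,\dots,E_T)$. Put $\vartheta=1/(800\ln T)$. While $t>800$, perform a step with $b=\max\{1,\lfloor\vartheta t\rfloor\}$. If $b\ge2$, then $t-b\ge t/2\ge1/\vartheta>800$. So the process ends with exactly $800$ wires in each row.

Let $\mu_1,\dots,\mu_L$ be the successive values of $\mu$; they are not random. We have $\vartheta/2\le b/t\le\max\{\vartheta,1/t\}$ and $b/t\le\ln(t/(t-b))$. Hence
\begin{equation}\label{eq:sched}
\sum_s\mu_s\le\ln T,\qquad L\le1600\ln^2T,\qquad \sum_s\mu_s^2\le\vartheta\ln T+\sum_{t>800}t^{-2}\le\frac1{400}.
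\end{equation}
Each step exposes $O(T^2)$ wires and has at most $T^2(3K^2+1)2^{h+1}\le K^6$ outcomes. This proves items 1 and 2.

To prove item 3, suppose that there is an $\eps$-accurate response that agrees with $f$ at the root.

\medskip\noindent\textbf{The errors are small.}
The final rows are $\wt u=\wt W_1\cdots\wt W_L$ and $\wt v=\wt V_1\cdots\wt V_L$. The initial rows have norm $\sqrt K$ and zero error. Apply Lemma~\ref{lem:step} repeatedly, starting with $R=\lambda$. By \eqref{eq:sched} and $h\le2\ln T$,
\begin{equation}\label{eq:err}
\|e(\wt u)\|,\ \|e(\wt v)\|\le\lambda(1+2\ln T)+L\delta\sqrt K\le2000\,\delta\ln^2T\cdot\sqrt K\le\sqrt K/4 .
\end{equation}
Also $\|\wt u\|,\|\wt v\|\le\sqrt K$.

\medskip\noindent\textbf{The two rows nearly differ by $U$.}
Let $u=W_1\cdots W_L$ and $v=V_1\cdots V_L$. (These rows are never exposed.) Let $S=S_L$ be the final unitary matrix. Since $S_{s-1}W_s=V_sS_s$ for every $s$, we have $Uu=vS$. Thus
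\begin{equation}\label{eq:sum}
u+vS=2\Pi u .
\end{equation}

The relations \eqref{eq:mom} hold at every step, conditionally on all earlier steps, and their right sides are deterministic multiples of $I$. Taking conditional expectations from the last step to the first, we obtain
\[
\E uu^*\preceq I,\qquad \E u\wt u^*=\E\wt u\wt u^*=\rho I,\qquad\text{where }\rho=\prod_s(1-\mu_s^2)\ge1-\frac1{400}.
\]
Therefore $\E(u-\wt u)(u-\wt u)^*\preceq(1-\rho)I$. The same holds for $v,\wt v$. So for every fixed real matrix $N$ with $K$ columns,
\begin{equation}\label{eq:close}
\|N(u-\wt u)\|,\ \|N(v-\wt v)\|\le|N|/20,\qquad \|N\wt u\|=\sqrt\rho\,|N| .
\end{equation}

Put $z=\wt u+\wt vS$. By \eqref{eq:sum}, $z=2\Pi\wt u+U(u-\wt u)+(\wt v-v)S$. Hence, by \eqref{eq:Pi} and \eqref{eq:close},
\begin{equation}\label{eq:z}
\|z\|\ge2\sqrt{\rho K/2}-\sqrt K/10\ge1.3\sqrt K .
\end{equation}
On the other hand, $Y(u+vS)=0$ by \eqref{eq:Pi} and \eqref{eq:sum}. Lemma~\ref{lem:lift} gives $|Y|^2\le(1+30\eps)K\le2K$. So by \eqref{eq:close},
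\begin{equation}\label{eq:Yz}
\|Yz\|\le\|Y(\wt u-u)\|+\|Y(\wt v-v)\|\le|Y|/10\le0.15\sqrt K .
\end{equation}

\noindent\textbf{The contradiction.}
Let $\zeta=\Phi(\wt u)+\Phi(\wt v)S=Yz+e(\wt u)+e(\wt v)S$. By \eqref{eq:err} and \eqref{eq:Yz}, we have $\|\zeta\|\le0.65\sqrt K$. Now expand
\[
|\zeta|^2=|\Phi(\wt u)|^2+|\Phi(\wt v)|^2+2\sum_{a,a'=1}^{800}\ip{\Phi(\wt u_a)}{\Phi(\wt v_{a'})S_{a'a}},
\]
and expand $|z|^2$ in the same way. Every block $S_{a'a}$ is a contraction, so Lemma~\ref{lem:lift} gives
\[
\bigl||\zeta|^2-|z|^2\bigr|\le30\eps\bigl(|\wt u|^2+|\wt v|^2+1600|\wt u||\wt v|\bigr).
\]
The expectation of the right side is at most $30\cdot1602\,\eps K<0.01K$. By \eqref{eq:z}, $\|\zeta\|^2\ge1.68K$. This contradicts $\|\zeta\|\le0.65\sqrt K$.
\end{proof}

\section{Applications -- online embeddings and outer extensions}\label{sec:apps}
We now derive Theorems~\ref{thm:online} and~\ref{thm:batch}. In the statements about distortion, we add the origin as the first point and normalize the map as in Claim~\ref{cl:norm}. The normalization depends only on the first two images, and it keeps the image of $X$ in $\R^m$. So it suffices to rule out $9\eps$-accurate maps on at most $n-1$ unit vectors.

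\begin{proof}[Proof of Theorem~\ref{thm:online}]
Let
\begin{equation}\label{eq:par}
T=\Bigl\lfloor\min\bigl\{\exp\bigl((9\cdot10^{11}\eps)^{-1/4}\bigr),\,n^{1/7}\bigr\}\Bigr\rfloor,\qquad k=\Bigl\lfloor\frac{\ln n}{8\ln(1/\eps_T)}\Bigr\rfloor .
\end{equation}
Then $9\eps\le\eps_T$ and $\eps_T^{-4k}\le\sqrt n$. By choosing $\eps_0$ small and $n_0$ large, we may assume that $T$ exceeds any given constant. Since $\ln(1/\eps_T)=O(\ln\ln T)$, we have $k\ge1$ and
\begin{equation}\label{eq:K}
K/4=kT/2=\Omega\Bigl(\frac{T\ln n}{\ln\ln T}\Bigr),\qquad\text{so}\qquad K/4\ge\sqrt T\ln n .
\end{equation}

Suppose that an online algorithm has target dimension $m\le K/4$. Present the set $X$ of Theorem~\ref{thm:tree} to it, let $f$ be the resulting map, and take the query tree for $f$. For each node, run the algorithm on the vectors along the path from the root to that node, in a fixed order and without repetitions. Every path contains $O(n^{2/7}\ln^2n)\sqrt n\le n-1$ vectors. The outputs therefore form an $\eps_T$-accurate response, which is impossible. Hence $m>K/4$, and the first bound follows from \eqref{eq:par} and \eqref{eq:K}.

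For the second bound, take $k=1$ and $T=\lfloor c'\sqrt n/\ln^9n\rfloor$, where $c'$ is a small constant. Every path contains $O(T^2\ln^{18}T)\le n-1$ vectors. If $\eps\le c/\ln^4n$ and $c$ is small enough, then $9\eps\le\eps_T$. The same argument gives $m>T/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Choose $T$ and $k$ as in \eqref{eq:par}. Since $\ln n\ge1/\eps$, the minimum in \eqref{eq:par} is attained by the first term. By \eqref{eq:K}, the hypothesis on $m$ implies $m\le K/4$ if $c$ is small enough. Take $X$ from Theorem~\ref{thm:tree}. Given $f$, let $X'$ be the set of \emph{all} vectors in the query tree.

Both $\ln T$ and $\ln K$ are $O((\ln n)^{1/4})$. So the tree has $\exp(O((\ln n)^{3/4}))$ leaves, and
\[
|X'|\le\exp\bigl(O((\ln n)^{3/4})\bigr)\cdot n^{2/7}\cdot\sqrt n\le n-1
\]
when $\eps_0$ is small enough. A $9\eps$-accurate outer extension of $f$ to $X'$ would give an $\eps_T$-accurate response to the tree, and there is none.
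\end{proof}

\section{An upper bound for two batches}\label{sec:upper}
In this section, we prove Theorem~\ref{thm:upper}. We split each vector into a bounded combination of points of $X$ and a remainder, and use the standard device of averaging over many splitting thresholds.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $J=\lceil4/\eps\rceil$ and $\gamma=4^{-J}\eps/2$. By the Johnson--Lindenstrauss lemma, applied to $X\cup\{0\}$, there is a linear map $G$ into $O(\gamma^{-2}\ln n)$ dimensions that is $\gamma$-accurate on $X$. Let $\mathcal C$ be the convex hull of $X\cup(-X)$. For $a,a'\in2^J\mathcal C$, bilinearity gives
\[
|\ip{Ga}{Ga'}-\ip{a}{a'}|\le4^J\gamma=\eps/2 .
\]
Let $P_jx$ be the point of $2^j\mathcal C$ nearest to $x$, and let $r_j(x)=x-P_jx$. Define
\[
f'(x)=J^{-1/2}\bigl(GP_1x,\dots,GP_Jx,\ r_1(x),\dots,r_J(x)\bigr).
\]
For $x\in X$, all the $r_j(x)$ vanish. So $f'$ is an outer extension of a map $f:X\to\R^m$ with $m=O(J\gamma^{-2}\ln n)\le\exp(O(1/\eps))\ln n$.

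Put $\omega_j(x)=\ip{r_j(x)}{P_jx}$. The set $2^j\mathcal C$ is convex and symmetric, so $|\ip{r_j(x)}{a}|\le\omega_j(x)$ for all $a\in2^j\mathcal C$. Taking $a=2P_{j-1}x$, we get
\[
|r_{j-1}(x)|^2\ge|r_j(x)|^2+2\ip{r_j(x)}{P_jx-P_{j-1}x}\ge|r_j(x)|^2+\omega_j(x).
\]
Hence $\sum_{j=1}^J\omega_j(x)\le|r_0(x)|^2\le1$ for every unit vector $x$. Furthermore,
\[
\bigl|\ip{x}{x'}-\ip{P_jx}{P_jx'}-\ip{r_j(x)}{r_j(x')}\bigr|\le\omega_j(x)+\omega_j(x').
\]
Averaging over $j$, we conclude that $|\ip{f'(x)}{f'(x')}-\ip{x}{x'}|\le2/J+\eps/2\le\eps$ for all unit vectors $x,x'$.
\end{proof}

\end{document}
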